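\documentclass[leqno]{article}
\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Om{\Omega}
\def\la{\lambda}
\def\ka{\kappa}
\def\te{\theta}
\def\eps{\varepsilon}
\def\ph{\varphi}
\def\cD{{\mathcal D}}
\def\cG{{\mathcal G}}
\def\one{{\bf 1}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\essinf}{ess\,inf}
\def\ms{\medskip}

\begin{document}

\title{Discreteness of spectrum, strict positivity and uniqueness
for the Stokes operator in arbitrary open sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
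\maketitle

\begin{abstract}
We give necessary and sufficient conditions, in terms of Wiener's capacity,
for the Stokes operator in an arbitrary open set $\Om\subset\R^n$ to have
discrete spectrum or to be strictly positive. A non-negative scalar potential
is allowed. In fact each eigenvalue is comparable to the corresponding
eigenvalue of the scalar Schr\"odinger operator, with constants depending
only on $n$.

We also prove that smooth solenoidal fields with compact support are dense
among all solenoidal fields in $H^1_0(\Om)$, for every open set of finite
measure and for every open set in the plane. In particular, the Dirichlet
problem for the Stokes system is uniquely solvable in every bounded open set.

Both results rest on a way of cutting off a solenoidal field near an
arbitrary set of small capacity while keeping it solenoidal.
\end{abstract}

\section{Introduction and main results}\label{S:intro}

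This paper deals with the Stokes system
\begin{equation*}
-\Delta u+Vu+\nabla p=\la u,\quad \dv u=0\quad\text{in }\Om,
\qquad u=0\quad\text{on }\partial\Om .
\end{equation*}
Here $\Om$ is any non-empty open set in $\R^n$, $n\ge2$, and
$V\in L^1_{loc}(\Om)$, $V\ge0$. All functions and vector fields are real, and
those in $H^1_0(\Om)$ are extended by zero to $\R^n$. Put
\begin{equation*}
h_V(u,u)=\int_\Om(|\nabla u|^2+V|u|^2)\,dx,\qquad
\cD_\sigma(\Om)=\{u\in C_c^\infty(\Om)^n\,|\,\dv u=0\}.
\end{equation*}
The {\it Stokes operator} $S_V$ is defined by closing the form $h_V$ from
$\cD_\sigma(\Om)$. It acts in the $L^2$-closure of $\cD_\sigma(\Om)$. Closing
the same form from the scalar functions in $C_c^\infty(\Om)$, we get the
Schr\"odinger operator $H_V=-\Delta+V$. For either operator let
\begin{equation*}
\la_k=\inf_{\dim E=k}\ \sup_{u\in E\setminus\{0\}}
\frac{h_V(u,u)}{\|u\|_2^2},\qquad k=1,2,\dots,
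\end{equation*}
where $E$ runs over subspaces of $\cD_\sigma(\Om)$ or of $C_c^\infty(\Om)$,
respectively. The operator has {\it discrete spectrum} if and only if
$\la_k\to\infty$. It is called {\it strictly positive} if $\la_1>0$.

We first recall what is known about $H_V$. Let $Q_d$ denote a closed cube with
edge length $d$ and edges parallel to the axes. Let $\capa(F)$ be the Wiener
capacity of a compact set $F$, i.e.\ the infimum of $\int|\nabla f|^2dx$ over
$f\in C_c^\infty$ equal to $1$ near $F$. If $n=2$ and $F\subset Q_d$, it is
taken relative to the disc concentric with $Q_d$ whose radius is twice the
diameter of $Q_d$. For $0<\gamma<1$ the Molchanov functional is
\begin{equation*}
M_\gamma(Q_d;V)=\inf_F\Big\{\int_{Q_d\setminus F}V\,dx\ \Big|\
Q_d\setminus\Om\subset F\subset Q_d,\
\capa(F)\le\gamma\capa(Q_d)\Big\},
\end{equation*}
where $F$ is compact and $\inf\emptyset=+\infty$. A.~Molchanov \cite{Mo}
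characterized the discreteness of spectrum of $H_V$ in terms of $M_\gamma$
with small $\gamma$. V.~Maz'ya did the same for strict positivity and for
operators of higher order (see \cite{Ma}). V.~Kondratiev, V.~Maz'ya and
M.~Shubin \cite{KMS} added a magnetic field, and Maz'ya and Shubin \cite{MS}
showed that every $\gamma\in(0,1)$ can be used for $H_V$.

In these works necessity is proved by multiplying a test function by a
cut-off function which vanishes on a set of small capacity. For the Stokes
operator this step fails, because it destroys the condition $\dv u=0$. In
homogenization theory the divergence is repaired hole by hole, which is
possible if the holes are well separated \cite{Al} or if their clustering is
under control \cite{GH}. A general set of small capacity has no such
structure. Nevertheless the criteria remain true.

\begin{theorem}\label{T:criteria}
Let $0<\gamma<1$.

$({\rm a})$ The spectrum of $S_V$ is discrete if and only if, for every
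$d>0$, $M_\gamma(Q_d;V)\to+\infty$ as the center of $Q_d$ goes to infinity.

$({\rm b})$ $S_V$ is strictly positive if and only if there exist $d>0$ and
$\varkappa>0$ such that $M_\gamma(Q_d;V)\ge\varkappa$ for all cubes $Q_d$.
\end{theorem}

This follows from the scalar criteria and a more precise statement.

\begin{theorem}\label{T:compare}
There exists $C_n>0$ such that for all $\Om$, $V$ and $k$
\begin{equation*}
C_n^{-1}\la_k(H_V)\le\la_k(S_V)\le C_n\la_k(H_V).
\end{equation*}
\end{theorem}

The substance here is the upper bound. A sharper lower bound in planar
domains, with $V=0$, can be found in \cite{Ke}.

\ms
In a general open set there is a more basic question: what does the boundary
condition mean? There are two natural spaces,
\begin{equation*}
J(\Om)=\text{the closure of $\cD_\sigma(\Om)$ in $H^1$},\qquad
\hat J(\Om)=\{u\in H^1_0(\Om)^n\,|\,\dv u=0\}.
\end{equation*}
Clearly $J(\Om)\subset\hat J(\Om)$. The orthogonal complement of the first
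space in the second consists of the solenoidal solutions $u\in H_0^1(\Om)^n$
of $-\Delta u+u+\nabla p=0$. So the equality of the two spaces is a uniqueness
theorem.

The equality is classical for bounded Lipschitz domains \cite{LS,Te}.
J.~Heywood \cite{He} found in 1976 that it can fail in unbounded domains; see
also O.~Ladyzhenskaya and V.~Solonnikov \cite{LS}, and Section III.4 of
\cite{Ga}. In the plane, where a stream function is available,
V.~\v Sver\'ak \cite{Sv} and G.~Del Nin and B.~Wu \cite{DW} treated rough
bounded sets under topological or regularity assumptions on the complement.
To our knowledge, the case of an arbitrary bounded open set has remained
open. We settle it in all dimensions.

\begin{theorem}\label{T:dense}
Let $\Om\subset\R^n$ be an open set such that
\begin{equation}\label{E:growth}
\liminf_{\rho\to\infty}\rho^{-2}\mes(\Om\cap B(0,\rho))<\infty .
\end{equation}
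Then $J(\Om)=\hat J(\Om)$. In particular, this is true for every open set of
finite measure in $\R^n$ and for every open set in $\R^2$.
\end{theorem}

\begin{corollary}\label{C:unique}
Let $\mes\Om<\infty$ and $f\in H^{-1}(\Om)^n$. There is exactly one
$u\in H^1_0(\Om)^n$ such that $\dv u=0$ and $-\Delta u+\nabla p=f$ in $\Om$
for some distribution $p$. If $\Om$ is the union of an increasing sequence of
open sets $\Om_j$, then $u$ is the $H^1$-limit of the solutions in $\Om_j$.
\end{corollary}

\begin{remark}\label{R:precise}{\rm
For $n\ge3$ the exponent $2$ in \eqref{E:growth} cannot be increased. This is
shown by known examples, one of which is recalled in Section~\ref{S:precise}.}
\end{remark}

The simplest form of our construction gives explicit constants. Let
$\pi_\te$ be the orthogonal projection onto the hyperplane $\te^\perp$, where
$\te\in S^{n-1}$, and let $d\te$ be the surface measure. For a compact set
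$K\subset\R^3$ and a unit vector $e$, the {\it drag} $D(K,e)$ is the infimum
of $\int|\nabla v|^2dx$ over the solenoidal fields $v\in L^6(\R^3)^3$ equal to
$e$ near $K$. Drag is commonly approximated by a multiple of capacity in the
physics literature \cite{HD}.

\begin{theorem}\label{T:drag}
For every compact $K\subset\R^3$ and every unit vector $e$
\begin{equation*}
\capa(K)\le D(K,e)\le\frac9{16}\int_{S^2}(\te\cdot e)^2\capa(\pi_\te K)\,d\te
\le\frac{3\pi}4\capa(K).
\end{equation*}
\end{theorem}

For the unit ball $\capa(\pi_\te K)=8$, so the middle inequality gives exactly
Stokes' value $6\pi$.

\begin{remark}{\rm
The idea of the proofs is as follows. Any superposition of flows along
straight lines is solenoidal. So instead of cutting off points near a set, we
cut off the lines which meet it. Projections do not increase capacity
\cite{La}, and this controls the cut-off function in $H^{1/2}$. The missing
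half of a derivative comes from the velocity averaging lemma of F.~Golse,
P.-L.~Lions, B.~Perthame and R.~Sentis \cite{GLPS}. The same cut-off function
can be inserted into the formula of M.~Bogovski\u\i\ \cite{Bo} for solutions
of $\dv w=\sigma$. In the proof of Theorem~\ref{T:dense} this allows us to
compare the mean values of a pressure on neighboring cubes, and then to
truncate these mean values.}
\end{remark}

\section{Preliminaries}\label{S:prelim}

Here we collect the scalar tools. The three lemmas of this section are proved
in the Appendix. We write $\langle f\rangle_A$ for the mean value of $f$ on
$A$, and $B_R=B(0,R)$.

To treat all $n\ge2$ at once we use the Bessel capacity
\begin{equation*}
\Capa(A)=\inf\{\|f\|^2_{H^1(\R^n)}\ |\ f\ge1
\text{ a.e.\ in a neighborhood of }A\}.
\end{equation*}
Let $G$ be the fundamental solution of $1-\Delta$. It is positive and radially
decreasing. Near $0$ it is comparable to $|x|^{2-n}$, or to $\log(1/|x|)$ if
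$n=2$. The following facts are standard (see \cite{AH}, Chapters 2, 6 and 9).
The capacity is subadditive, and $\Capa(A)$ is the infimum of the capacities
of open sets containing $A$. If $f\in H^1$ is quasi-continuous, then
$\Capa\{f\ge t\}\le t^{-2}\|f\|_{H^1}^2$. Quasi-continuous elements of
$H^1_0(\Om)$ vanish quasi-everywhere outside $\Om$. Every bounded open set $U$
has an {\it equilibrium potential} $\psi=G*\mu$, where $\mu$ is a positive
measure on $\bar U$. It is lower semicontinuous, and
\begin{equation*}
0\le\psi\le1,\qquad \psi=1\ \text{on }U,\qquad
\mu(\R^n)=\|\psi\|^2_{H^1}=\Capa(U).
\end{equation*}

For a function $f(x,\te)$ on $\R^n\times S^{n-1}$ put
\begin{align*}
\|f\|_*^2&=\int_{S^{n-1}}\int_\R
\|f(\cdot+t\te,\te)\|^2_{H^{1/2}(\te^\perp)}\,dt\,d\te\\
&=(2\pi)^{-n}\iint(1+|\pi_\te\xi|^2)^{1/2}|\hat f(\xi,\te)|^2\,d\xi\,d\te .
\end{align*}

\begin{lemma}\label{L:aver}{\rm (A form of the averaging lemma of
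\cite{GLPS}.)}
\begin{equation*}
\Big\|\int_{S^{n-1}}f(\cdot,\te)\,d\te\Big\|_{H^1(\R^n)}
\le C_n\big(\|f\|_*+\|\te\cdot\nabla_xf\|_*\big).
\end{equation*}
\end{lemma}

The other two lemmas are needed only in Section~\ref{S:dense}. For
$k=0,1,\dots$ let $d_k=2^{-k}$ and $R_k=(1-d_k^2\Delta)^{-1}$ in $\R^n$. Let
$R_k^\Om$ be the same resolvent for the Dirichlet Laplacian in $\Om$, preceded
by restriction to $\Om$ and followed by extension by zero. Then
$0\le R^\Om_kf\le R_kf$ for $f\ge0$, so both operators extend to bounded
functions by monotone convergence. The function
\begin{equation*}
\ph_k=1-R_k^\Om1
\end{equation*}
measures the size of $\R^n\setminus\Om$ at the scale $d_k$. It takes values in
$[0,1]$, is smooth in $\Om$, and equals $1$ everywhere outside $\Om$.

A {\it cube of level $k$} is a cube $Q$ with edge length $d_Q=d_k$ and center
$x_Q\in d_k\Z^n$. Put $B(Q,L)=B(x_Q,Ld_Q)$.

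\begin{lemma}\label{L:phi}
Let $Q$ be a cube of level $k$ and $L\ge\sqrt n$. With $C=C(n,L)$:

$({\rm a})$ $\ph_k-\ph_{k+1}=\frac34R^\Om_{k+1}\ph_k\ge0$.

$({\rm b})$ $\langle\ph_k\rangle_{B(Q,L)}\le C\essinf_{B(Q,L)}\ph_k$. Hence
both of these numbers are comparable to $\langle\ph_k\rangle_Q$.

$({\rm c})$ The set $\{\ph_k\ge1/2\}\cap\bar B(Q,L)$, dilated by $d_k^{-1}$,
has capacity $\Capa$ at most $C\langle\ph_k\rangle_Q$.

$({\rm d})$ If $u\in H^1_0(\Om)$, then
$d_k^{-2}\int\ph_k|u|^2dx\le\|\nabla u\|_2^2$, and the left hand side tends to
$0$ as $k\to\infty$.
\end{lemma}

Given $\eps\in(0,1)$, we call a cube $Q$ of level $k$ {\it good} if
$\langle\ph_k\rangle_Q\le\eps$, and {\it bad} otherwise. The next lemma
consists of a Hardy type inequality and a Wiener type estimate.

\begin{lemma}\label{L:bad}
Let $L\ge\sqrt n$. With $C=C(n,L,\eps)$:

$({\rm a})$ For $u\in H^1_0(\Om)$, summing over the bad cubes of all levels,
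\begin{equation*}
\sum_{Q\ \rm bad}d_Q^{\,n-2}\langle|u|\rangle_{B(Q,L)}^2
\le C\|\nabla u\|_2^2 .
\end{equation*}

$({\rm b})$ Let $W_k$ be the union of the balls $B(Q,L)$ over the bad cubes of
levels $k$ and $k+1$. Then almost every point belongs to at most $C$ of the
sets $W_k\cap\{\ph_{k+1}<1/2\}$, $k\ge0$.
\end{lemma}

\section{Cutting off solenoidal fields}\label{S:cut}

In this section $R>0$ is fixed, and the constants $c,C$ depend only on $n$ and
$R$. The following proposition replaces multiplication by a cut-off function.

\begin{proposition}\label{P:cut}
For every open set $U\subset B_{2R}$ there is an open set $U^*$ such that
$U\subset U^*\subset B_{2R}$, $\Capa(U^*)\le C\Capa(U)$, and the following
holds. Let $\Capa(U)\le\ka\le c$ and $v\in C_c^\infty(B_R)^n$. Let
$\sigma\in H^1(\R^n)$ be supported in $\bar B_R$, vanish on $U^*$, and satisfy
$\int\sigma\,dx=0$. Assume that
\begin{equation*}
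\|v\|_{C^2}\le M,\qquad\|\sigma\|_\infty\le M,\qquad
\|\sigma-\dv v\|_{H^1}\le M\sqrt\ka .
\end{equation*}
Then there is a field $w\in H^1(\R^n)^n$, supported in $\bar B_R\setminus U$,
such that
\begin{equation*}
\dv w=\sigma,\qquad\|w-v\|_{H^1}\le CM\sqrt\ka,\qquad\|w\|_\infty\le CM .
\end{equation*}
\end{proposition}

We prove it after three lemmas. Let $U\subset B_{2R}$ be open with
$\Capa(U)\le\ka$, and let $\psi=G*\mu$ be its equilibrium potential. Define
\begin{equation*}
\chi(x,\te)=1-\min\Big\{1,\int G(\pi_\te(x-y))\,d\mu(y)\Big\}.
\end{equation*}
This Borel function takes values in $[0,1]$. It depends only on the unoriented
line through $x$ with the direction $\te$.

\begin{lemma}\label{L:shadow}
$({\rm a})$ $\chi(x,\te)=0$ if $x\in U$.

$({\rm b})$ $\int(1-\chi(x,\te))\,d\te\le C\psi(x)$ if $x\in\bar B_R$.

$({\rm c})$ $\|1-\chi(\cdot,\te)\|^2_{H^{1/2}(\te^\perp)}\le\ka$ for every
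$\te$.
\end{lemma}

{\bf Proof.} Since $G(\pi_\te z)\ge G(z)$, the integral in the definition of
$\chi$ is at least $\psi(x)$. This gives (a).

For (b) it suffices to check that $\int G(\pi_\te z)\,d\te\le CG(z)$ for
$|z|\le3R$. We have $|\pi_\te z|=|z|\sin\alpha$, where the angle $\alpha$
between $z$ and $\te$ has density proportional to $\sin^{n-2}\alpha$. If
$n\ge3$, this density cancels the factor $\sin^{2-n}\alpha$. If $n=2$, we use
the integrability of $\log\sin\alpha$.

To prove (c), integrate $(1+|\xi|^2)^{-1}$ in the direction $\te$. This shows
that the restriction of $2G$ to $\te^\perp$ is the kernel of
$(1-\Delta)^{-1/2}$ in $\te^\perp$. So $1-\chi=\min(1,g)$, where
$(1-\Delta)^{1/2}g=\nu/2$ and $\nu$ is the image of $\mu$ under $\pi_\te$. The
scalar product in $H^{1/2}$ can be written as
\begin{equation*}
(f_1,f_2)=\int f_1f_2\,dx+\iint(f_1(x)-f_1(y))(f_2(x)-f_2(y))\,j(x-y)\,dx\,dy
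\end{equation*}
with $j\ge0$. Therefore, if $\nu$ is smooth, then $f=\min(1,g)$ satisfies
\begin{equation*}
(f,f)\le(f,g)=\frac12\int f\,d\nu\le\ka .
\end{equation*}
The general case follows by mollifying $\nu$ and taking a weak limit.
$\square$

\ms
We record the rules for estimating $\|\cdot\|_*$. They concern functions
$f,g$ of $(x,\te)$ which vanish for $|x|>10R$. Put
\begin{equation*}
N(f)=\|f\|_*+\sqrt\ka\,\|f\|_\infty .
\end{equation*}
Bounded Lipschitz functions are multipliers in $H^{1/2}$, and
$\|fg\|_{H^{1/2}}\le C(\|f\|_\infty\|g\|_{H^{1/2}}+\|g\|_\infty\|f\|_{H^{1/2}})$.
Together with Lemma~\ref{L:shadow}(c) this gives:

\ms
(i) $N(\chi f)\le CN(f)$. If $N(g)\le C\sqrt\ka$, then $N(gf)\le CN(f)$.

(ii) If $|g|+|\nabla_xg|\le C$, then $N(gf)\le CN(f)$ and
$N((1-\chi)g)\le C\sqrt\ka$.

\ms\noindent
The next two rules are clear from the definition of the norm:

\ms
(iii) $N$ does not change if $f(x,\te)$ is replaced by $f(x+t\te,\te)$.

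(iv) If $a=a(x)$, then $\|a\|_*^2\le C\|a\|_2\|a\|_{H^1}$.

\begin{lemma}\label{L:matrix}
The symmetric matrix
\begin{equation*}
A(x)=\frac n{|S^{n-1}|}\int\te\otimes\te\;\chi(x,\te)\,d\te
\end{equation*}
has solenoidal columns, vanishes on $U$, and satisfies $0\le A\le I$ and
$\|A-I\|_{H^1(B_R)}\le C\sqrt\ka$.
\end{lemma}

{\bf Proof.} The columns are solenoidal because $\te\cdot\nabla_x\chi=0$.
Replacing $\chi$ by $1$ gives the matrix $I$, so only the last estimate needs
a proof. Fix $\zeta\in C_c^\infty(B_{2R})$ with $\zeta=1$ on $B_R$, and apply
Lemma~\ref{L:aver} to $f=\te_i\te_j(1-\chi)\zeta$. By (ii), both $f$ and
$\te\cdot\nabla_xf=\te_i\te_j(1-\chi)\,\te\cdot\nabla\zeta$ have norms at most
$C\sqrt\ka$. $\square$

\begin{lemma}\label{L:div}
There exist $\tau\in(0,1)$ and $c>0$, depending only on $n$ and $R$, with the
following property. Let $\ka\le c$, and let $X$ be the space of all
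$a\in H^1\cap L^\infty$ with $\int a\,dx=0$ which vanish a.e.\ outside the set
$Z=\bar B_R\cap\{\psi\le\tau\}$. Then for every $\sigma\in X$ there is a field
$w$, supported in $\bar B_R\setminus U$, such that
\begin{equation*}
\dv w=\sigma,\qquad
\|w\|_{H^1}\le C(\|\sigma\|_{H^1}+\sqrt\ka\,\|\sigma\|_\infty),\qquad
\|w\|_\infty\le C\|\sigma\|_\infty .
\end{equation*}
\end{lemma}

{\bf Proof.} Fix $b_0\in C_c^\infty(B_R)$ with $b_0\ge0$, $\int b_0\,dx=1$.
Put $b=qb_0(1-\psi/\tau)_+$, where the number $q$ is chosen so that
$\int b\,dx=1$. If $c$ is small in terms of $\tau$, then $1\le q\le2$. The
function $b$ vanishes outside $Z$, and $0\le b\le2b_0$.

Write $\chi[x,y]$ for the value of $\chi$ on the line through $x$ and $y$. For
bounded $a$ supported in $\bar B_R$ put
\begin{equation*}
Ea(x)=\int(1-\chi[x,y])\,a(y)\,dy,\qquad\Gamma a=a\,Eb-b\,Ea .
\end{equation*}
The kernel of $E$ is symmetric, so $\int\Gamma a\,dx=0$. By
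Lemma~\ref{L:shadow}(b), we have $\int_{B_R}(1-\chi[x,y])\,dy\le C\tau$ for
$x\in Z$. So by Schur's test we can fix $\tau$ such that
\begin{equation}\label{E:contr}
\|Eb\|_{L^\infty(Z)}\le\tfrac18,\qquad
\|\Gamma a\|_r\le\tfrac14\|a\|_r\quad\text{for }a\in X,\ r=2,\infty .
\end{equation}
With $\tau$ fixed, we have
\begin{equation}\label{E:b}
b=qb_0+b_1,\qquad\|b_1\|_\infty\le C,\qquad\|b_1\|_{H^1}\le C\sqrt\ka .
\end{equation}

\ms
{\it Step 1: the equation $a-\Gamma a=\sigma$.} Take $\zeta$ as in the
previous proof. In polar coordinates, $\zeta Ea$ is the integral over $\te$ of
\begin{equation*}
(1-\chi(x,\te))\,\zeta(x)\int_0^{3R}a(x+t\te)\,t^{n-1}dt .
\end{equation*}
Applying $\te\cdot\nabla_x$ and integrating by parts in $t$, we get two terms
of the same form. In one of them $\zeta$ is replaced by $\te\cdot\nabla\zeta$,
and in the other $t^{n-1}$ is replaced by $-(n-1)t^{n-2}$. So
Lemma~\ref{L:aver} and the rules (i)--(iii) give
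\begin{equation*}
\|\zeta Ea\|_{H^1}\le CN(a),\qquad\|\zeta Eb_0\|_{H^1}\le C\sqrt\ka .
\end{equation*}
By \eqref{E:b}, also $\|\zeta Eb\|_{H^1}\le C\sqrt\ka$. Hence $\Gamma$ maps
$X$ into $X$. If $a\in X$, then $\nabla a=0$ a.e.\ outside $Z$. Using
\eqref{E:contr}, \eqref{E:b} and then (iv), we obtain
\begin{equation*}
\|\Gamma a\|_{H^1}\le\tfrac14\|a\|_{H^1}+CN(a)
\le\tfrac12\|a\|_{H^1}+C(\|a\|_2+\sqrt\ka\,\|a\|_\infty).
\end{equation*}
This inequality and \eqref{E:contr} show that the series
$a=\sum_{j\ge0}\Gamma^j\sigma$ converges in $H^1\cap L^\infty$. Its sum lies
in $X$ and satisfies
\begin{equation}\label{E:a}
a-\Gamma a=\sigma,\qquad\|a\|_\infty\le2\|\sigma\|_\infty,\qquad
N(a)\le C(\|\sigma\|_{H^1}+\sqrt\ka\,\|\sigma\|_\infty).
\end{equation}

\ms
{\it Step 2: transport along segments.} Put $w(x)=\int\te f(x,\te)\,d\te$,
where
\begin{equation*}
f(x,\te)=\chi(x,\te)\int_0^\infty\!\!\int_0^\infty
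a(x-s\te)\,b(x+t\te)\,(s+t)^{n-1}\,ds\,dt .
\end{equation*}
(For $\chi\equiv1$ this is Bogovski\u\i's formula.) The integrand vanishes
unless $s+t\le2R$ and $x\in\bar B_R$. So $w$ is supported in
$\bar B_R\setminus U$, and $\|w\|_\infty\le C\|a\|_\infty$. The function
$\chi$ is constant along the line $x+\R\te$. Differentiating along this line,
we find
\begin{equation*}
\te\cdot\nabla_xf=\chi(x,\te)\Big[a(x)\int_0^\infty b(x+t\te)\,t^{n-1}dt
-b(x)\int_0^\infty a(x-s\te)\,s^{n-1}ds\Big].
\end{equation*}
Now integrate over $\te$. Since $\int b\,dx=1$ and $\int a\,dx=0$, we get
\begin{equation*}
\dv w=a(1-Eb)+b\,Ea=a-\Gamma a=\sigma .
\end{equation*}
By \eqref{E:b} and (i)--(iv), the products $\chi\,a(x-s\te)\,b(x+t\te)$ have
norms $\|\cdot\|_*$ at most $CN(a)$, uniformly in $s,t\in[0,2R]$. Hence
$\|f\|_*+\|\te\cdot\nabla_xf\|_*\le CN(a)$. It remains to apply
Lemma~\ref{L:aver} and \eqref{E:a}. $\square$

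\bigskip
{\bf Proof of Proposition \ref{P:cut}.} Put $U^*=B_{2R}\cap\{\psi>\tau\}$.
This set is open, contains $U$, and $\Capa(U^*)\le\tau^{-2}\Capa(U)$. Let $A$
be the matrix of Lemma~\ref{L:matrix} constructed for $U^*$ instead of $U$.
Its columns are solenoidal, so no derivatives of $A$ enter $\dv(Av)$:
\begin{equation*}
\sigma':=\sigma-\dv(Av)=(\sigma-\dv v)
+\sum_{i,j}(\delta_{ij}-A_{ij})\,\partial_iv_j .
\end{equation*}
Thus $\|\sigma'\|_{H^1}\le CM\sqrt\ka$ and $\|\sigma'\|_\infty\le CM$. Also
$\sigma'$ has integral zero and vanishes on $U^*$ and outside $\bar B_R$, so
$\sigma'\in X$. Let $w'$ be the solution of $\dv w'=\sigma'$ given by
Lemma~\ref{L:div}. Then $w=Av+w'$ has the required properties. $\square$

\section{Discreteness of spectrum and positivity}\label{S:spec}

{\bf Proof of Theorem \ref{T:compare}.} Let $\la>\la_k(H_V)$. Tile $\R^n$ by
cubes $Q_d$ with $\la d^2=\delta$, where $\delta=\delta(n)\in(0,1)$ is small.
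Mark a cube if there is $f\in C_c^\infty(\Om)$ such that
\begin{equation}\label{E:marked}
\int_{Q_d}(|\nabla f|^2+Vf^2)\,dx<\la\int_{Q_d}f^2dx .
\end{equation}

At least $k$ cubes are marked. Otherwise every $k$-dimensional subspace of
$C_c^\infty(\Om)$ would contain $f\ne0$ with zero mean value on each marked
cube. By the Poincar\'e inequality and $\pi^2d^{-2}>\la$, this $f$ would
violate \eqref{E:marked} on all cubes. This would give $\la_k(H_V)\ge\la$.

Take a marked cube and rescale it to a unit cube $Q$, so that $\la$ becomes
$\delta$ and $V$ is multiplied by $d^2$. Replace $f$ by $|f|$ and normalize it
in $L^2(Q)$. Then $\int_QVf^2dx\le\delta$, and the Poincar\'e inequality gives
$\|1-f\|^2_{H^1(Q)}\le C\delta$.

Fix $n$ disjoint balls of radius $2R$, $R=R(n)$, with closures in the interior
of $Q$. Consider one of them, and take its center as the origin. The set
$U=B_{2R}\cap\{f<1/2\}$ is open. Multiplying $2(1-f)$ by a fixed cut-off
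function, we see that $\Capa(U)\le C\delta$. Apply Proposition~\ref{P:cut} with
$\sigma=0$ and a fixed $v\in\cD_\sigma(B_R)$, $\|v\|_2=1$. We obtain a
solenoidal field $w$ supported in $\bar B_R\cap\{f\ge1/2\}$, which is a compact
subset of $\Om$. If $\delta$ is small, then
\begin{equation*}
\|w\|_2\ge\tfrac12,\qquad\|\nabla w\|_2\le C,\qquad
\int V|w|^2dx\le4\|w\|_\infty^2\int_QVf^2dx\le C .
\end{equation*}
Since $w$ is bounded, its mollifications converge to it in the norm
$(h_V+\|\cdot\|_2^2)^{1/2}$. They belong to $\cD_\sigma(\Om)$.

Scaling back, we get $nk$ fields in $\cD_\sigma(\Om)$ with disjoint supports
and with Rayleigh quotients at most $Cd^{-2}=C_n\la$. Each of them has a
non-zero component whose Rayleigh quotient obeys the same bound. Letting
$\la\downarrow\la_k(H_V)$, we conclude that
\begin{equation}\label{E:nk}
\la_{nk}(S_V)\le C_n\la_k(H_V),\qquad\la_{nk}(H_V)\le C_n\la_k(H_V).
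\end{equation}
The first inequality contains the upper bound of the theorem. For the lower
bound, drop the condition $\dv u=0$. This gives the direct sum of $n$ copies of
$H_V$, so
\begin{equation*}
\la_k(S_V)\ge\la_{\lceil k/n\rceil}(H_V)\ge C_n^{-1}\la_k(H_V)
\end{equation*}
by the second inequality in \eqref{E:nk}. $\square$

\bigskip
{\bf Proof of Theorem \ref{T:criteria}.} Both statements hold with $H_V$ in
place of $S_V$, by the theorems in Section 2 of \cite{MS}. By
Theorem~\ref{T:compare}, the conditions $\la_k\to\infty$ and $\la_1>0$ hold for
$S_V$ exactly when they hold for $H_V$. $\square$

\section{Uniqueness: sufficiency}\label{S:dense}

In this section we prove Theorem~\ref{T:dense}. Fix $u\in\hat J(\Om)$ and a
continuous linear functional $T$ on $H^1(\R^n)^n$ which vanishes on
$\cD_\sigma(\Om)$. By the Hahn--Banach theorem it suffices to show that
$T(u)=0$. There is a function $\Phi\in L^2(\R^n)$, $\Phi\ge0$, such that
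\begin{equation}\label{E:Phi}
|T(v)|\le\int\Phi\,(|v|+|\nabla v|)\,dx,\qquad v\in H^1(\R^n)^n .
\end{equation}
By the theorems of de Rham and Ne\v cas (\cite{Te}, Chapter I, Propositions 1.1
and 1.2), there is a pressure $p\in L^2_{loc}(\Om)$ such that
\begin{equation}\label{E:p}
T(v)=-\int p\,\dv v\,dx
\end{equation}
for all $v\in H^1$ with compact support in $\Om$. We have no information about
$p$ near $\partial\Om$.

Fix $\beta\in C_c^\infty((-1,1)^n)$ with $\beta\ge0$ and
$\sum_{m\in\Z^n}\beta(x-m)=1$; then $\int\beta\,dx=1$. Put
$\beta_Q(x)=\beta((x-x_Q)/d_Q)$. Two cubes are {\it neighbors} if their levels
differ by at most $1$ and $\supp\beta_Q$ meets $\supp\beta_{Q'}$. Let
$R=6\sqrt n$ and $B_Q=B(Q,R)$. This ball contains $\supp\beta_{Q'}$ for all
neighbors $Q'$ of $Q$. For neighbors of the same level $k$ define
\begin{equation*}
\omega_{QQ'}(x)=d_k^{-n}(x_Q-x_{Q'})\int_0^1
\beta_{Q'}\big(x-t(x_Q-x_{Q'})\big)\,dt .
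\end{equation*}
Then $\omega_{QQ'}\in C_c^\infty(B_Q)^n$ and
$\dv\omega_{QQ'}=d_k^{-n}(\beta_{Q'}-\beta_Q)$.

The number $\eps=\eps(n)$ in the definition of good cubes will be fixed in the
next lemma. Let $\cG_k$ be the set of good cubes of level $k$. For any cube of
level $k$ put
\begin{equation*}
\ka_Q=\langle\ph_k\rangle_Q+\eps d_k^3 .
\end{equation*}
(The second term only serves to make $\ka_Q$ positive.) The constants $C$ in
this section depend only on $n$.

We start by assigning to each good cube a mean value of the pressure.

\begin{lemma}\label{L:P}
If $\eps$ is small enough, then there are real numbers $P_Q$, indexed by the
good cubes, with the following properties. If $Q\in\cG_k$ and $Q'$ is a good
neighbor of level $k$ or $k-1$, then
\begin{equation}\label{E:P1}
|P_Q-P_{Q'}|\le Cd_k^{-n/2}\|\Phi\|_{L^2(B_Q\cap\{\ph_k<1/2\})} .
\end{equation}
If $Q'$ has level $k$, then also
\begin{equation}\label{E:P2}
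|P_Q-P_{Q'}-T(\omega_{QQ'})|\le C\sqrt{\ka_Q}\;d_k^{-n/2}\|\Phi\|_{L^2(B_Q)} .
\end{equation}
\end{lemma}

{\bf Proof.} When working near $Q$, we measure capacities and Sobolev norms in
the variable $(x-x_Q)/d_Q$. For neighbors these measurements differ by bounded
factors. No constant in this proof depends on $\eps$.

Let $Q\in\cG_k$. By Lemma~\ref{L:phi}(c) there is an open set $U_Q$ such that
\begin{equation*}
\{\ph_k\ge1/2\}\cap\bar B_Q\subset U_Q\subset B(Q,2R),\qquad
\Capa(U_Q)\le C\ka_Q .
\end{equation*}
In particular, $\bar B_Q\setminus U_Q$ is a compact subset of $\Om$. Let
$U_Q^*$ be the set provided by Proposition~\ref{P:cut}.

Let $\psi_Q$ be the equilibrium potential of the union of the sets
$U^*_{Q''}$, where $Q''$ runs over the good neighbors of $Q$ of levels $k$ and
$k+1$, including $Q$ itself. For these cubes $\ka_{Q''}\le C\ka_Q$ by
Lemma~\ref{L:phi}(a),(b). Hence $\|\psi_Q\|^2_{H^1}\le C\ka_Q\le2C\eps$. Put
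\begin{equation*}
\sigma_Q=\frac{\beta_Q(1-\psi_Q)}{\int\beta_Q(1-\psi_Q)\,dx},\qquad
P_Q=\int p\,\sigma_Q\,dx .
\end{equation*}
For small $\eps$ we have
\begin{equation}\label{E:sigma}
\|d_k^n\sigma_Q\|_\infty\le C,\qquad
\|d_k^n\sigma_Q-\beta_Q\|_{H^1}\le C\sqrt{\ka_Q}.
\end{equation}
The number $P_Q$ is well defined, because $\sigma_Q$ is supported in
$\bar B_Q\setminus U_Q$.

Let $Q'$ be as in the lemma. By construction both $\sigma_Q$ and $\sigma_{Q'}$
vanish on $U_Q^*$. If $Q'$ has level $k$, take $v=\omega_{QQ'}$ and
$\ka=C\ka_Q$. If it has level $k-1$, take $\ka=C\eps$ and any
$v\in C_c^\infty(B_Q)^n$ with
$\dv v=d_{Q'}^{-n}\beta_{Q'}-d_Q^{-n}\beta_Q$. Up to translation and scaling,
only finitely many such fields are needed.

In the rescaled variable, $d_k^{n-1}v$ and $d_k^n(\sigma_{Q'}-\sigma_Q)$
satisfy the conditions of Proposition~\ref{P:cut} with $U=U_Q$ and $M\le C$.
This follows from \eqref{E:sigma}, provided $\eps$ is small. Returning to the
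variable $x$, we obtain a field $w$ supported in $\bar B_Q\setminus U_Q$ such
that
\begin{equation*}
\dv w=\sigma_{Q'}-\sigma_Q,\qquad
\|w-v\|_2+\|\nabla(w-v)\|_2\le C\sqrt\ka\;d_k^{-n/2}.
\end{equation*}
By \eqref{E:p}, $P_Q-P_{Q'}=T(w)$. Now \eqref{E:P1} follows by applying
\eqref{E:Phi} to $w$, and \eqref{E:P2} by applying it to $w-v$. $\square$

\ms
From now on $\eps$ is fixed. For an arbitrary family of real numbers
$q=(q_Q)$, indexed by the good cubes, define the smooth vector fields
\begin{equation*}
Z_k[q]=\sum_{Q,Q'\in\cG_k}(q_Q-q_{Q'})\,\beta_{Q'}\nabla\beta_Q .
\end{equation*}
This is Whitney's formula for the $1$-form associated with a cochain. For
$q=P$ it approximates $\nabla p$ in the following sense.

\begin{lemma}\label{L:limit}
$\displaystyle T(u)=\lim_{k\to\infty}\int Z_k[P]\cdot u\,dx$.
\end{lemma}

{\bf Proof.} In this proof all cubes have level $k$, and $d=d_k$. Put
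$c_{QQ'}=\int\beta_{Q'}\nabla\beta_Q\cdot u\,dx$. This number vanishes unless
$Q,Q'$ are neighbors, and $|c_{QQ'}|\le Cd^{n-1}\langle|u|\rangle_{B_Q}$. By
Lemma~\ref{L:phi}(b),(d),
\begin{equation}\label{E:eta}
\eta_k^2:=\sum_Q\ka_Qd^{n-2}\langle|u|\rangle^2_{B_Q}
\le Cd^{-2}\int\ph_k|u|^2dx+Cd\,\|u\|_2^2\to0 .
\end{equation}

Consider the linear operator $\Pi_ku=\sum c_{QQ'}\omega_{QQ'}$, where the sum
is over all pairs of neighbors, good or bad. If a pair contains a bad cube,
then $\ka_Q\ge C^{-1}$. So the part of the sum coming from such pairs has
$H^1$-norm at most $C\eta_k$. For the other pairs we use \eqref{E:P2} and the
Cauchy--Schwarz inequality. We obtain
\begin{equation}\label{E:ZPi}
\Big|\int Z_k[P]\cdot u\,dx-T(\Pi_ku)\Big|\le C\eta_k\|\Phi\|_2 .
\end{equation}

Let us check that $\Pi_ke=e$ for every constant vector $e$. By scaling we may
take $d=1$. The sum of $\omega_{QQ'}$ over the pairs with $x_Q-x_{Q'}=m$ is
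the constant vector $m$. Hence
\begin{equation*}
\Pi_0e=\int\beta\,(e\cdot\nabla)\Lambda\,dx,\qquad
\Lambda(x)=\sum_{m\in\Z^n}m\,\beta(x-m).
\end{equation*}
The map $\Lambda(x)-x$ is periodic. The integral of a periodic function
against $\beta$ equals its integral over a period cell. So the derivative of
$\Lambda(x)-x$ contributes nothing, and $\Pi_0e=e$.

The operator $\Pi_k$ is local at the scale $d$ and reproduces constants. So
the Poincar\'e inequality gives
$\|\nabla\Pi_ku\|_2+d^{-1}\|\Pi_ku-u\|_2\le C\|\nabla u\|_2$. Therefore
$\Pi_ku\to u$ weakly in $H^1$, and the lemma follows from \eqref{E:eta} and
\eqref{E:ZPi}. $\square$

\ms
We have not yet used the condition $\dv u=0$. It implies that
$\int Z_k\cdot u\,dx$ changes with $k$ only through contributions from places
where good cubes meet bad ones.

Say that $Q$ is {\it present} at $x$ if $x\in\supp\beta_Q$. Let $N_k$ be the
closed set of points at which some bad cube of level $k$ or $k+1$ is present.
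By Lemma~\ref{L:phi}(a),(b), $\ph_k\ge C^{-1}$ a.e.\ on $N_k$. Hence by
Lemma~\ref{L:phi}(d)
\begin{equation}\label{E:Nk}
\|u\|_{L^2(N_k)}=o(2^{-k})\quad\text{as }k\to\infty .
\end{equation}
Let $m_k[q](x)$ be the maximum of $|q_Q-q_{Q'}|$ over all
$Q,Q'\in\cG_k\cup\cG_{k+1}$ present at $x$, or $0$ if there are no such cubes.
Define a seminorm
\begin{equation*}
\|q\|_u=\int m_0[q]\,|u|\,dx+\sum_{k\ge0}2^k\int_{N_k}m_k[q]\,|u|\,dx .
\end{equation*}
Call $q$ {\it admissible} if $\|q\|_u<\infty$ and $m_k[q]\in L^2(\R^n)$ for
every $k$. Admissible families form a linear space.

\begin{lemma}\label{L:functional}
$({\rm a})$ For every admissible $q$ the limit
\begin{equation*}
\ell(q)=\lim_{k\to\infty}\int Z_k[q]\cdot u\,dx
\end{equation*}
exists, and $|\ell(q)|\le C\|q\|_u$.

$({\rm b})$ If an admissible family $q$ is bounded, and $q_Q=0$ for all
sufficiently large $|x_Q|$, then $\ell(q)=0$.

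$({\rm c})$ The family $P$ is admissible.
\end{lemma}

{\bf Proof.} (a) Put
\begin{equation*}
g_k=\sum_{Q\in\cG_k}q_Q\beta_Q,\qquad
s_k=\sum_{Q\in\cG_{k+1}}\ \sum_{Q'\in\cG_k}(q_Q-q_{Q'})\,\beta_Q\beta_{Q'} .
\end{equation*}
On the open set $\R^n\setminus N_k$ each of the families
$\{\beta_Q\}_{Q\in\cG_k}$ and $\{\beta_Q\}_{Q\in\cG_{k+1}}$ is a partition of
unity. Therefore on this set
\begin{equation}\label{E:exact}
Z_k=\nabla g_k,\qquad Z_{k+1}=\nabla g_{k+1},\qquad s_k=g_{k+1}-g_k ,
\end{equation}
and so $Z_{k+1}-Z_k-\nabla s_k$ vanishes there. At all points of $\R^n$
\begin{equation*}
|Z_k|+|Z_{k+1}|+|s_k|+|\nabla s_k|\le C2^km_k[q].
\end{equation*}
In particular $s_k\in H^1(\R^n)$. Since $u$ is solenoidal in $\R^n$, we have
$\int\nabla s_k\cdot u\,dx=0$. It follows that
\begin{equation*}
\Big|\int(Z_{k+1}-Z_k)\cdot u\,dx\Big|\le C2^k\int_{N_k}m_k[q]\,|u|\,dx .
\end{equation*}
Summing over $k$ and adding the term with $Z_0$, we get (a).

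(b) Now $g_k\in C_c^\infty(\R^n)$, so $\int\nabla g_k\cdot u\,dx=0$. The field
$Z_k-\nabla g_k$ is bounded by $C2^k\sup|q_Q|$. By \eqref{E:exact} it vanishes
outside $N_k\cap B$, where the ball $B$ does not depend on $k$. Hence
\begin{equation*}
\Big|\int Z_k\cdot u\,dx\Big|\le
C\sup|q_Q|\,(\mes B)^{1/2}\,2^k\|u\|_{L^2(N_k)},
\end{equation*}
which tends to $0$ by \eqref{E:Nk}.

(c) Let $Q_0$ be any cube of level $k$ or $k+1$. By \eqref{E:P1} and the
inequality $\ph_{k+1}\le\ph_k$, on $\supp\beta_{Q_0}$ we have
\begin{equation*}
m_k[P]\le Cd_k^{-n/2}\|\Phi\|_{L^2(B(Q_0,3R)\cap\{\ph_{k+1}<1/2\})} .
\end{equation*}
This gives $\|m_k[P]\|_2\le C\|\Phi\|_2$, so the first term in $\|P\|_u$ is
finite. For the remaining terms we sum over the bad cubes $Q_0$ and use the
Cauchy--Schwarz inequality. With $W_k$ defined by $L=3R$, the sum over $k$ in
$\|P\|_u$ is at most
\begin{equation*}
C\Big(\sum_{Q_0\ \rm bad}d_{Q_0}^{\,n-2}\langle|u|\rangle^2_{B(Q_0,3R)}
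\Big)^{1/2}
\Big(\sum_{k\ge0}\int_{W_k\cap\{\ph_{k+1}<1/2\}}\Phi^2dx\Big)^{1/2}.
\end{equation*}
By Lemma~\ref{L:bad} this does not exceed $C\|\nabla u\|_2\|\Phi\|_2$.
$\square$

\bigskip
{\bf Proof of Theorem \ref{T:dense}.} By Lemma~\ref{L:limit}, $T(u)=\ell(P)$.
We will approximate $P$ by families of the kind considered in
Lemma~\ref{L:functional}(b).

First truncate the values: $P^M_Q=\max(-M,\min(M,P_Q))$. Both $m_k[P^M]$ and
$m_k[P-P^M]$ are at most $m_k[P]$, and the latter tends to $0$ pointwise as
$M\to\infty$. So $P^M$ is admissible, and $\|P-P^M\|_u\to0$ by dominated
convergence. It remains to show that $\ell(P^M)=0$ for each $M$.

Take $\zeta\in C_c^\infty(B_2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_1$.
Put $q^\rho_Q=\zeta(x_Q/\rho)P^M_Q$ and $D_\rho=\{|x|>\rho/2\}$. For large
$\rho$
\begin{equation*}
m_k[P^M-q^\rho]\le m_k[P]\,\one_{D_\rho}
+CM2^{-k}\rho^{-1}\one_{D_\rho\cap B_{3\rho}} .
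\end{equation*}
The contribution of the first term to $\|P^M-q^\rho\|_u$ tends to $0$ as
$\rho\to\infty$, by dominated convergence. Since $u$ vanishes outside $\Om$,
the second term contributes at most
\begin{equation*}
CM\,\frac{\mes(\Om\cap B_{3\rho})^{1/2}}{\rho}
\Big(\|u\|_{L^2(D_\rho)}+\sum_{k\ge0}\|u\|_{L^2(N_k\cap D_\rho)}\Big).
\end{equation*}
By \eqref{E:Nk} the expression in parentheses is finite and tends to $0$. By
\eqref{E:growth} the fraction is bounded along some sequence $\rho\to\infty$.
Thus $q^\rho$ is admissible, and $\|P^M-q^\rho\|_u\to0$ along this sequence.
Since $\ell(q^\rho)=0$, we get $\ell(P^M)=0$. Hence $T(u)=0$. $\square$

\bigskip
{\bf Proof of Corollary \ref{C:unique}.} Since $\mes\Om<\infty$, the Dirichlet
integral defines an equivalent scalar product in $H^1_0(\Om)^n$. By de Rham's
theorem, the equation means that $(\nabla u,\nabla v)=f(v)$ for all
$v\in J(\Om)$. This has exactly one solution in $J(\Om)$, and
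$J(\Om)=\hat J(\Om)$. The solution in $\Om_j$ is the orthogonal projection of
$u$ onto $J(\Om_j)$. These subspaces increase and their union is dense in
$J(\Om)$, which gives the convergence. $\square$

\section{Uniqueness: precision}\label{S:precise}

To justify Remark~\ref{R:precise} we recall a domain with two outlets, of the
type studied in \cite{He,LS}. Let $n\ge3$, $1/(n-1)<\alpha\le1$, and
\begin{equation*}
\Om=\{(x',x_n)\,|\ |x'|<g(x_n)\},\qquad g(t)=(1+t^2)^{\alpha/2}.
\end{equation*}
Then $\mes(\Om\cap B_\rho)=O(\rho^{1+\alpha(n-1)})$, and the exponent can be
made arbitrarily close to $2$. Take a smooth function $\omega$ with integral
$1$ and with compact support in the open unit ball of $\R^{n-1}$. The field
\begin{equation*}
u=g^{1-n}\,\omega(x'/g)\,\big(x'g'/g,\ 1\big),\qquad g=g(x_n),
\end{equation*}
is solenoidal, and $|u|+|\nabla u|\le Cg^{1-n}$. Since
$\int g^{1-n}dt<\infty$, cutting off in $x_n$ shows that $u\in\hat J(\Om)$. The
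flux through the section $x_n=0$ is a continuous functional on $H^1_0(\Om)^n$
which vanishes on $\cD_\sigma(\Om)$. The flux of $u$ equals $1$, so
$u\notin J(\Om)$.

\section{Drag and capacity}\label{S:drag}

{\bf Proof of Theorem \ref{T:drag}.} The first inequality follows by
considering the scalar function $v\cdot e$. The last one holds because
contractions do not increase the Newtonian capacity (\cite{La}, Chapter II).

To prove the middle inequality, put
$\mathcal E(f)=(2\pi)^{-2}\int_{\te^\perp}|\xi|\,|\hat f|^2d\xi$ for
$f\in C_c^\infty(\te^\perp)$. Harmonic extension to the two half-spaces shows
that $\capa(\pi_\te K)$ is the infimum of $2\mathcal E(f)$ over $f$ equal to
$1$ near $\pi_\te K$. After a small rotation, such an $f$ also serves for all
nearby directions. In particular, $\capa(\pi_\te K)$ is upper semicontinuous
in $\te$.

Let $\Theta(\te)$ be a continuous function greater than $\capa(\pi_\te K)$. By
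a partition of unity on $S^2$ and the convexity of $\mathcal E$, there is a
smooth family $f_\te\in C_c^\infty(\te^\perp)$ with uniformly bounded supports
such that $2\mathcal E(f_\te)\le\Theta(\te)$ and $f_\te(\pi_\te x)=1$ for $x$
in a fixed neighborhood of $K$. The field
\begin{equation*}
v(x)=\frac3{4\pi}\int_{S^2}\te\,(\te\cdot e)\,f_\te(\pi_\te x)\,d\te
\end{equation*}
is smooth and solenoidal, equals $e$ near $K$, and is $O(|x|^{-2})$ at
infinity. Its Fourier transform is
\begin{equation*}
\hat v(\xi)=\frac3{2|\xi|}\int_{S^2\cap\xi^\perp}
\te\,(\te\cdot e)\,\hat f_\te(\xi)\,ds(\te),
\end{equation*}
where $ds$ is the arc length. On the unit circle Bessel's inequality gives
$|\int\te\,a(\te)\,ds|^2\le\pi\int|a|^2ds$. Also, for $F\ge0$,
\begin{equation*}
\int_{\R^3}\int_{S^2\cap\xi^\perp}F(\xi,\te)\,ds\,d\xi
=\int_{S^2}\int_{\te^\perp}|\xi|\,F(\xi,\te)\,d\xi\,d\te .
\end{equation*}
By Plancherel's formula we obtain
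\begin{equation*}
\|\nabla v\|_2^2\le\frac98\int_{S^2}(\te\cdot e)^2\mathcal E(f_\te)\,d\te
\le\frac9{16}\int_{S^2}(\te\cdot e)^2\,\Theta(\te)\,d\te .
\end{equation*}
It remains to let $\Theta$ decrease to $\capa(\pi_\te K)$. $\square$

\section*{Appendix: Proofs of Lemmas \ref{L:aver}, \ref{L:phi}, \ref{L:bad}}

{\bf Proof of Lemma \ref{L:aver}.} Put
$W=(1+(\te\cdot\xi)^2)(1+|\pi_\te\xi|^2)^{1/2}$. We claim that
$\int W^{-1}d\te\le C(1+|\xi|^2)^{-1}$. This is clear for $|\xi|\le1$, so let
$|\xi|>1$. Where $|\te\cdot\xi|\ge|\xi|/2$, we have $W\ge|\xi|^2/4$. On the
rest of the sphere $|\pi_\te\xi|\ge|\xi|/2$, and the variable
$t=\te\cdot\xi/|\xi|$ has bounded density. So this part contributes at most
$C|\xi|^{-1}\int_\R(1+t^2|\xi|^2)^{-1}dt\le C|\xi|^{-2}$.

The Cauchy--Schwarz inequality now gives
\begin{equation*}
(1+|\xi|^2)\Big|\int\hat f\,d\te\Big|^2\le C\int W|\hat f|^2d\te ,
\end{equation*}
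and we integrate over $\xi$. $\square$

\bigskip
{\bf Proof of Lemma \ref{L:phi}.} Write $d=d_k$, $\ph=\ph_k$ and $h=1-\ph$.
The function $h$ is the increasing limit of $R_k^\Om\one_{B_j}$ as
$j\to\infty$. By the local energy estimate, $\zeta h\in H^1_0(\Om)$ for every
$\zeta\in C_c^\infty(\R^n)$. In $\Om$ the function $h$ is smooth and positive,
and $-d^2\Delta h=\ph$. In particular, $\ph$ as we defined it is
quasi-continuous.

(a) For $f\in L^2$ the resolvent identity reads
$R^\Om_kf=R^\Om_{k+1}(\frac14f+\frac34R^\Om_kf)$. Let $f$ increase to $1$.

(b) Test the equation for $h$ with $\zeta\min(h/t,1)$, where
$0\le\zeta\in C_c^\infty(\R^n)$. Discard the non-negative term containing
$|\nabla h|^2$ and let $t\to0$. We get $(1-d^2\Delta)\ph\ge0$ in all of
$\R^n$. So (b) is the weak Harnack inequality for non-negative supersolutions
(\cite{GT}, Theorem 8.18).

(c) By scaling let $d=1$. Take a standard cut-off function $\zeta$ which
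equals $1$ on $\bar B(Q,L)$ and is supported in $B(Q,2L)$. Testing the
equation with $\zeta^2h$, we find
\begin{equation*}
\int\zeta^2|\nabla\ph|^2dx=\int\zeta^2h\ph\,dx
+\frac12\int(h^2-1)\Delta(\zeta^2)\,dx\le C\int_{B(Q,2L)}\ph\,dx .
\end{equation*}
By (b), $\|\zeta\ph\|^2_{H^1}\le C\langle\ph\rangle_Q$. The set in question is
contained in $\{\zeta\ph\ge1/2\}$, so (c) follows.

(d) For $u\in C_c^\infty(\Om)$, integration by parts gives
\begin{equation*}
\int|\nabla u|^2dx=\int h^2|\nabla(u/h)|^2dx+\int\frac{-\Delta h}{h}|u|^2dx
\ge d^{-2}\int\ph|u|^2dx .
\end{equation*}
The resulting inequality extends to $H^1_0(\Om)$. It shows that $\ph_k\to0$ in
$L^1_{loc}(\Om)$. For $u\in C_c^\infty(\Om)$ we therefore have
$d_k^{-2}\int\ph_k|u|^2dx=\int\ph_k\Delta(|u|^2)\,dx\to0$. The general case
follows by density and the uniform bound. $\square$

\bigskip
{\bf Proof of Lemma \ref{L:bad}.} (a) Put $f=|u|\in H^1_0(\Om)$ and
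$D_k=R_k-R_k^\Om$. For $t\ge0$ we have
$\sum_kd_k^{-2}\big(d_k^2t/(1+d_k^2t)\big)^2\le Ct$. Apply the spectral theorem
to the Laplacians in $\R^n$ and in $\Om$, and write
$D_kf=(f-R_k^\Om f)-(f-R_kf)$. This gives
\begin{equation}\tag{A.1}\label{E:square}
\sum_kd_k^{-2}\|D_kf\|_2^2\le C\|\nabla f\|_2^2\le C\|\nabla u\|_2^2 .
\end{equation}

Note that if $g\in L^2$ and $R_kg\ge0$, then $D_kg\ge0$. Indeed, $z=D_kg$
solves $(1-d_k^2\Delta)z=0$ in $\Om$. Its negative part is at most
$|R^\Om_kg|$, hence belongs to $H^1_0(\Om)$. Using it as a test function, we
see that it vanishes.

Let $Q$ be a bad cube of level $k$, and $B=B(Q,L)$. Increasing $L$ only
strengthens the assertion, so we may assume that
$R_k\one_{\R^n\setminus B}\le\eps/2$ on $Q$. There is $c=c(n,L)>0$ such that
\begin{equation*}
G(x-y)\ge c\int_{B_L}G(x-y')\,dy'\qquad\text{for all }x\in\R^n,\ y\in B_L .
\end{equation*}
For $|x|\le2L$ this follows from the positivity and integrability of $G$. For
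$|x|>2L$ it follows from the boundedness of $\nabla\log G$ away from the
origin. After scaling we get $R_kf\ge c\langle f\rangle_BR_k\one_B$ on $\R^n$.
By the previous paragraph,
\begin{equation*}
D_kf\ge c\langle f\rangle_BD_k\one_B
\ge c\langle f\rangle_B\big(\ph_k-R_k\one_{\R^n\setminus B}\big).
\end{equation*}
Taking mean values on $Q$, we obtain
$\langle D_kf\rangle_Q\ge\frac12c\eps\langle f\rangle_B$. Therefore
\begin{equation*}
d_k^{n-2}\langle f\rangle_B^2\le Cd_k^{-2}\int_Q|D_kf|^2dx .
\end{equation*}
It remains to sum over $Q$ and $k$ and to use \eqref{E:square}.

(b) Let $Q$ be a bad cube of level $k$ or $k+1$. Choose $L'=L'(n,L)$ so that
for $B'=B(Q,L')$ we have $R_{k+1}\one_{\R^n\setminus B'}\le1/4$ on $B(Q,L)$. By
Lemma~\ref{L:phi}(a),(b), $\ph_k\ge c\eps$ a.e.\ on $B'$, where $c=c(n,L)>0$.
Hence, a.e.\ on $B(Q,L)\cap\{\ph_{k+1}<1/2\}$,
\begin{equation*}
\ph_k-\ph_{k+1}=\tfrac34R^\Om_{k+1}\ph_k
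\ge\tfrac34c\eps\,R^\Om_{k+1}\one_{B'}
\ge\tfrac34c\eps\big(1-\ph_{k+1}-\tfrac14\big)\ge\tfrac3{16}c\eps .
\end{equation*}
The sequence $\ph_k(x)$ decreases and stays in $[0,1]$. So at a given point
this can happen for at most $16/(3c\eps)$ values of $k$. $\square$

\begin{thebibliography}{99}

\bibitem{AH} D.~R.~Adams, L.~I.~Hedberg, {\it Function Spaces and Potential
Theory}, Springer, 1996.

\bibitem{Al} G.~Allaire, Homogenization of the Navier--Stokes equations in open
sets perforated with tiny holes. I, {\it Arch. Rational Mech. Anal.} {\bf 113}
(1991), 209--259.

\bibitem{Bo} M.~E.~Bogovski\u\i, Solution of the first boundary value problem
for the equation of continuity of an incompressible medium, {\it Dokl. Akad.
Nauk SSSR} {\bf 248} (1979), 1037--1040.

\bibitem{DW} G.~Del Nin, B.~Wu, Approximation of divergence-free vector fields
vanishing on rough planar sets, arXiv preprint, 2024.

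\bibitem{Ga} G.~P.~Galdi, {\it An Introduction to the Mathematical Theory of the
Navier--Stokes Equations. Steady-State Problems}, 2nd ed., Springer, 2011.

\bibitem{GT} D.~Gilbarg, N.~S.~Trudinger, {\it Elliptic Partial Differential
Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{GH} A.~Giunti, R.~M.~H\"ofer, Homogenisation for the Stokes equations
in randomly perforated domains under almost minimal assumptions on the size of
the holes, {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} {\bf 36} (2019),
1829--1868.

\bibitem{GLPS} F.~Golse, P.-L.~Lions, B.~Perthame, R.~Sentis, Regularity of the
moments of the solution of a transport equation, {\it J. Funct. Anal.} {\bf 76}
(1988), 110--125.

\bibitem{He} J.~G.~Heywood, On uniqueness questions in the theory of viscous
flow, {\it Acta Math.} {\bf 136} (1976), 61--102.

\bibitem{HD} J.~B.~Hubbard, J.~F.~Douglas, Hydrodynamic friction of arbitrarily
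shaped Brownian particles, {\it Phys. Rev. E} {\bf 47} (1993), R2983--R2986.

\bibitem{Ke} J.~P.~Kelliher, Eigenvalues of the Stokes operator versus the
Dirichlet Laplacian in the plane, {\it Pacific J. Math.} {\bf 244} (2010),
99--132.

\bibitem{KMS} V.~Kondratiev, V.~Maz'ya, M.~Shubin, Discreteness of spectrum and
strict positivity criteria for magnetic Schr\"odinger operators, {\it Comm.
Partial Differential Equations} {\bf 29} (2004), 489--521; arXiv:math/0206140.

\bibitem{LS} O.~A.~Ladyzhenskaya, V.~A.~Solonnikov, Some problems of vector
analysis and generalized formulations of boundary value problems for the
Navier--Stokes equations, {\it Zap. Nauchn. Sem. LOMI} {\bf 59} (1976), 81--116.

\bibitem{La} N.~S.~Landkof, {\it Foundations of Modern Potential Theory},
Springer, 1972.

\bibitem{Ma} V.~Maz'ya, {\it Sobolev Spaces}, Springer, 1985.

\bibitem{MS} V.~Maz'ya, M.~Shubin, Discreteness of spectrum and positivity
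criteria for Schr\"odinger operators, {\it Ann. of Math.} {\bf 162} (2005),
919--942; arXiv:math/0305278.

\bibitem{Mo} A.~M.~Molchanov, On conditions for discreteness of the spectrum of
self-adjoint differential equations of the second order, {\it Trudy Moskov. Mat.
Obshch.} {\bf 2} (1953), 169--199.

\bibitem{Sv} V.~\v Sver\'ak, On optimal shape design, {\it J. Math. Pures Appl.}
{\bf 72} (1993), 537--551.

\bibitem{Te} R.~Temam, {\it Navier--Stokes Equations. Theory and Numerical
Analysis}, North-Holland, 1977.

\end{thebibliography}

\end{document}
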